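# Doubles of critical CoHAs and their invariance under mutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a double of the Kontsevich–Soibelman cohomological Hall algebra (CoHA) of an arbitrary quiver with potential. The quiver need not be symmetric, and the whole CoHA is doubled, not only its spherical part. The double has a triangular decomposition, acts on the critical cohomology of framed moduli spaces, and carries a deformed Drinfeld coproduct extending the Joyce–Liu vertex coproduct. Our main theorem is that its category of modules is invariant under mutation of the quiver with potential. On characters the equivalence is a cluster transformation.

## 0. Introduction

The CoHA of a quiver with potential $(Q,W)$ [KS] behaves like the positive half of a Yangian. Jindal, Kaubrys and Latyntsev [JKL] gave it a vertex coproduct and, for symmetric $Q$, a Cartan part. They leave the non-symmetric case open. They also record the expectation, from work in progress of Bramley and Dimofte, that the line operators of a four-dimensional gauge theory are governed by a *double* of the CoHA.

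Such a theory, like a Calabi–Yau-three category, is described by many quivers with potential. These are related by mutation, and their CoHAs differ. This raises two questions. Does the double exist for every $(Q,W)$? Does it depend on the choice of quiver? We answer both.

### 0.1. The double

Let $(Q,W)$ be any quiver with polynomial potential, invariant under a torus $T$, which may be trivial. Let $\mathcal A^+$ be its critical CoHA and $\mathcal A^-$ the compactly supported version. Let $\mathcal H$ be the polynomial ring in the coefficients of monic Laurent series $h_i(z)$, $i\in Q_0$. A *weight* is a pair $\omega=(\gamma,\nu)\in\mathbb Z^{Q_0}\times\mathbb Z^{Q_0}$. Here $\gamma$ is a grading and $\nu_i$ is the degree of $h_i(z)$.

**Theorem A** (Proposition 2.4, Theorem 2.5). *There is an algebra $\mathcal D_{Q,W}$, with orthogonal idempotents $1_\omega$, for which multiplication gives isomorphisms*
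$$\mathcal A^+\otimes\mathcal H\otimes\mathcal A^-\xrightarrow{\ \sim\ }\mathcal D_{Q,W}1_\omega .$$
*Its two halves satisfy the explicit cross relation (2.5). It acts on the critical cohomology of every moduli space of cyclic framed representations, and faithfully on their direct sum.*

### 0.2. The deformed Drinfeld coproduct

**Theorem B** (Theorem 3.1). *$\mathcal D_{Q,W}$ has a vertex coproduct $\Delta(u)$ which is an algebra homomorphism. On $\mathcal A^+$ it is the Joyce–Liu coproduct, bosonised by $\mathcal H$.*

In particular the CoHA of a non-symmetric quiver can be bosonised, as asked in [JKL, §4.5, §5.3]. As suggested there, the Cartan part consists of the coefficients of the full Joyce $R$-matrix. Its degree is recorded by the idempotents.

### 0.3. Mutation

Let $k$ be a vertex without loops, and let $(Q',W')$ be the mutation at $k$ (§5.1). Two-cycles are allowed. Define $\omega\mapsto\omega'$ by
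$$\gamma'_k=\sum_{k\to l}\gamma_l-\gamma_k,\qquad \nu'_k=-\nu_k,\qquad \gamma'_j=\gamma_j,\qquad \nu'_j=\nu_j+\#\{k\to j\}\,\nu_k\quad(j\ne k).\tag{0.1}$$

**Theorem C** (Theorem 5.2). *There is an equivalence*
$$\Phi_k:\ \mathcal D_{Q,W}\text{-Mod}\ \xrightarrow{\ \sim\ }\ \mathcal D_{Q',W'}\text{-Mod}.$$
*It takes the module of a framing adapted to $k$ (a parity condition) to the module of the mutated framing. It preserves finite-dimensionality. If $N$ is finite-dimensional, then*
$$\operatorname{ch}\Phi_kN=\sum_\omega \dim N_\omega\; X^{\omega'}\,(1+X^{\delta_k'})^{\nu_k},$$
*where $\delta'_k$ is the image under (0.1) of the weight shift of the $k$th simple root.*

Polynomial changes of variables and removal of trivial summands of the potential do not change the double (§5.4). We do not treat formal potentials, and we do not claim that $\Phi_k$ respects $\Delta(u)$.

### 0.4. Why should such structure exist?

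For one vertex without loops, the double is the Clifford algebra of the form $(p,q)\mapsto\operatorname{Res}(p\,q\,h)$ on polynomials. If $h$ is rational, the rank of this form is the number of poles of $h$. Mutation replaces $h$ by $h^{-1}$, whose form has rank the number of zeros of $h$. The two algebras therefore differ by a matrix factor of size $2^{|\deg h|}$. This explains why Theorem C is a Morita equivalence, and where the cluster transformation comes from.

Our proof runs this computation in families, as an identity between complexes of sheaves on a space of matrices. It then applies vanishing cycles.

### 0.5. Relation to earlier work

Soibelman [So] proposed that raising and lowering operators on framed moduli spaces should form a "full CoHA". Xiao [Xi] treated one vertex. Doubles of *spherical* subalgebras were studied by Yang–Zhao [YZ] and Rapčák–Soibelman–Yang–Zhao [RSYZ]. Cao–Okounkov–Zhou–Zhou [COZZ] construct spherical doubles and $R$-matrix Yangians for symmetric quivers. Our residue functional is an additive version of the contour integrals used for shuffle algebras by Neguţ [Ne]. Our cross relation rests on Davison's bialgebra theorem [Da].

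Theorem C is a Calabi–Yau-three analogue of Cramer's theorem on double Hall algebras [Cr]. Its model is the odd reflection of super Yangians [Mo]. Such reflections have been studied for particular quiver Yangians by Bao [Ba], and Weyl mutations by Galakhov–Gavshin–Morozov [GGM]. Cluster transformations of Donaldson–Thomas series go back to Kontsevich–Soibelman and Nagao [Na]. Gaiotto–Grygoryev–Li [GGL] proposed categorifying such identities. The maps $\sigma_\pm$ of §4 are the simplest nonabelian stable envelopes [AO].

## 1. Preliminaries

### 1.1. Cohomological Hall algebras

The torus $T$ scales an arrow $\alpha$ with weight $t_\alpha$. All cohomology is $T$-equivariant and tensored with $\mathbb K=\operatorname{Frac}\mathrm H_T(\mathrm{pt})$. Koszul signs for the cohomological degree are understood, and we do not shift by dimensions. Appendix A lists what we use about vanishing cycles.

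Let $\pi:\mathfrak M_d\to\mathcal M_d$ be the map from the stack of $d$-dimensional representations to its affine quotient. Set
$$\mathcal A^+_d=\mathrm H(\mathcal M_d,\pi_*\varphi_W\mathbb Q),\qquad \mathcal A^-_d=\mathrm H_c(\mathcal M_d,\pi_*\varphi_{-W}\mathbb Q),\qquad \mathcal N_d=\mathrm H_c(\mathcal M_d,\pi_*\mathbb Q).$$
If $W$ is homogeneous for a positive grading of the arrows, $\mathcal A^-$ is the nilpotent CoHA of $-W$. There is a cup product $\mathcal A_d^-\otimes\mathcal A_d^+\to\mathcal N_d$.

The Hall product $*$ and the direct sum pullback $\oplus^*$ are maps of complexes on the $\mathcal M_d$ [DM], so they act on all three spaces. In $a*a'$ the subrepresentation is on the left. We write $\oplus^*a=a_1\otimes a_2$, with summation implied. If $a$ is a class, $A$ denotes the universal representation on which it lives, and also its dimension vector and its set of Chern roots.

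### 1.2. Framings

A *framing* $\mathsf F$ consists of:

- a new vertex $\infty$, with arrows to and from $Q_0$ and possibly loops;
- a torus $T\times T'$ scaling the arrows, where $T'$ scales only the new ones;
- an invariant potential $W_{\mathsf F}$ whose terms avoiding $\infty$ sum to $W$;
- a vector $\gamma_0\in\mathbb Z^{Q_0}$.

The arrows $\infty\to i$ and $i\to\infty$ are encoded by representations $F_i$ and $G_i$ of the torus. The framing is *free* if $W_{\mathsf F}=W$ and there are no loops at $\infty$.

A framed representation $V$ has $V_\infty=\mathbb C$. Those generated by $V_\infty$ are called *cyclic* and form a smooth variety $\mathrm{Hilb}_d$. Put
$$M_d=\mathrm H(\mathrm{Hilb}_d,\varphi_{W_{\mathsf F}}\mathbb Q),\qquad M^c_d=\mathrm H_c(\mathrm{Hilb}_d,\varphi_{-W_{\mathsf F}}\mathbb Q),$$
taken over the fraction field for $T\times T'$. These spaces are dual under $\langle m^c,m\rangle=\int m^c\cup m$. The Hall product makes $M$ a left $\mathcal A^+$-module and $M^c$ a left $\mathcal A^-$-module. We call $M_0$ the *vacuum space*.

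### 1.3. Euler classes and the Cartan series

Let $\zeta(A,B)$ be the Euler class of $-\mathrm{RHom}(A,B)$:
$$\zeta(A,B)=\prod_{\alpha:i\to j}\ \prod_{x\in A_i,\,y\in B_j}(y-x+t_\alpha)\Big/\prod_{i\in Q_0}\ \prod_{x\in A_i,\,y\in B_i}(y-x).$$
Framing arrows are included, and $V_\infty$ has Chern root $0$. The Euler form is $\chi(A,B)=-\deg\zeta(A,B)$. Define
$$h_i(z|V)=\frac{\prod_{\alpha:i\to j}\prod_{y\in V_j}(z-y-t_\alpha)}{\prod_{\alpha:j\to i}\prod_{y\in V_j}(z-y+t_\alpha)},\qquad \mathsf h(A|V)=\prod_i\prod_{z\in A_i}h_i(z|V)=(-1)^{\chi(A,V)}\frac{\zeta(A,V)}{\zeta(V,A)}.\tag{1.1}$$
The *weight* of $M_d$ is $(\gamma_0+d,\nu)$, where $\nu_i=\deg h_i(z|V)$. We write $\omega+e$ for the weight obtained by adding $e$ to $d$.

Let $\mathcal H=\mathbb K[h_{i,n}:i\in Q_0,\ n\ge1]$. On a space of weight $(\gamma,\nu)$ it acts by cup product, through the expansion $h_i(z|V)=z^{\nu_i}(1+\sum_n h_{i,n}z^{-n})$.

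### 1.4. Standard identities

**Lemma 1.1.** (1) *Every class in $M_d$ or $M_d^c$ extends to the stack of all framed representations.*

(2) *Take the free framing with $G_i=0$ and each $F_i$ trivial of rank $N$. The maps $\mathcal A_d^+\to M_d$ and $\mathcal A^-_d\to M^c_d$ given by acting on the vacuum are surjective. They are injective on any given finite-dimensional subspace once $N$ is large.*

*Proof.* We recall the argument of [DM]. Stratify the framed stack by the dimension of the subrepresentation generated by $V_\infty$. The strata are vector bundle stacks over products $\mathrm{Hilb}_{d'}\times\mathfrak M_{d''}$. Their direct images on the affine quotient are therefore pure, and restriction to $\mathrm{Hilb}_d$ is a split surjection of complexes.

In (2) the complement of $\mathrm{Hilb}_d$ has codimension tending to infinity with $N$. So restriction is split injective on any given perverse truncation for large $N$. Splittings survive the application of $\varphi$ and of $\mathrm H$ or $\mathrm H_c$. ∎

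On the stack of extensions, pullback from the middle term agrees with pullback of $\oplus^*$ from the outer terms. The projection formula therefore gives
$$(b*m^c)\cup m=(b\cup m_1)*(m^c\cup m_2),\qquad b\cup(a*a')=(b_1\cup a)*(b_2\cup a').\tag{1.2}$$

Now let $V=V_1\oplus V_2$, where $V_2$ is framed and $V_1$ is either unframed or carries a second framing. Invert the linear factors of $\zeta$ between the two summands. Then
$$\oplus^*(a*m)=\sum\zeta(A_1,V_2)\,\zeta(A_2,V_1)\,(a_1*m_1)\otimes(a_2*m_2),\tag{1.3}$$
where the two factors are inserted before multiplying. This is Davison's bialgebra theorem ([Da, Thm. 5.13], [BD, Prop. 5.5]). It is the localisation formula for the class of the Hall correspondence under the cocharacter scaling the first summand. Being an identity of correspondences, it holds for $\mathrm H_c$ too.

## 2. The double has a triangular decomposition

In this section we define the double by its action on framed moduli spaces, and then determine all its relations.

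### 2.1. The residue

**Lemma 2.1.** *The algebra $\mathcal N$ is generated by the spaces $\mathcal N_{\delta_i}=\mathbb K[z]\cdot[0]$.*

*Proof.* Scaling the arrows contracts $\mathcal M_e$. Hence $\mathcal N_e$ is the Borel–Moore homology of the stack of nilpotent representations. Stratify this stack by the dimensions of the socle layers.

Up to affine fibrations each stratum is a tower of Grassmann bundles over a classifying stack, so its cohomology is tautological. It is open in the stack of filtered representations with zero graded pieces, which is proper over its closure. By induction on strata, $\mathcal N_e$ is spanned by Hall products of tautological classes supported on zero representations. Each such class is a pushforward from the stack of complete flags, so it is a sum of products of generators. ∎

Let $R$ be a commutative $\mathbb K$-algebra, and let $\psi\in R[[z^{-1}]][z]$ be a symmetric series in the Chern roots $Z$ of dimension $e$. For $c=p_1*\dots*p_n\in\mathcal N_e$ a product of generators, set
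$$\operatorname{Res}_Z[c\,\psi]=\operatorname{Res}_{z_n}\cdots\operatorname{Res}_{z_1}\frac{p_1(z_1)\cdots p_n(z_n)\,\psi}{\prod_{j<l}\zeta(z_l,z_j)}.$$
We expand in $z_1\gg\dots\gg z_n$, and $\operatorname{Res}_z$ is the coefficient of $z^{-1}$. Only finitely many coefficients of $\psi$ contribute.

**Lemma 2.2.** *This extends to a well-defined linear functional of $c\in\mathcal N_e$. For $n\in\mathrm H_c(\mathrm{Hilb}_d,\mathbb Q)$ we have*
$$\int c*n=\int n\cdot\operatorname{Res}_Z\big[c/\zeta(V,Z)\big],\tag{2.1}$$
$$\operatorname{Res}\big[(c*c')\psi\big]=\operatorname{Res}_{Z'}\operatorname{Res}_Z\big[c\,c'\,\psi/\zeta(Z',Z)\big]\qquad(Z\gg Z').\tag{2.2}$$

*Proof.* An extension of a cyclic $V$ by the simple module $S_i$ is cyclic exactly when it does not split. These extensions form the projective bundle $\mathbb P\,\mathrm{Ext}^1(V,S_i)$. Pushforward along it sends $p(z)$ to $\operatorname{Res}_z p(z)/\zeta(V,z)$. Iterating gives (2.1) for products of generators, with any tautological insertion.

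Apply this to the vacuum of the framing in Lemma 1.1(2). It shows that for $g$ a symmetric polynomial, $\operatorname{Res}[c\,g/\prod z^N]$ depends only on $c$. Every $\psi$ can be truncated to this form without changing the residue. So the functional is well defined, and (2.2) follows from the definition. ∎

### 2.2. Definition of the double

For an operator $y:M^c_d\to M^c_{d+e}$, where $e\in\mathbb Z^{Q_0}$, define
$$y^\dagger=(-1)^{\chi(e,V)}\,y^{t}:M_{d+e}\to M_d .$$
Here $V$ is framed of dimension $d$, and $t$ denotes the transpose. The operation $\dagger$ reverses products up to signs depending only on the degrees. We let $b\in\mathcal A^-$ act on $M$ as the *lowering operator* $(b*{-})^\dagger$. By (1.2) and (2.1),
$$b\cdot m=\sum(-1)^{\chi(B,V_2)}\operatorname{Res}_B\!\left[\frac{b\cup m_1}{\zeta(V_2,B)}\right]m_2 .\tag{2.3}$$
Here $m$ is extended to the stack by Lemma 1.1. The residue is a combination of tautological classes of $V_2$, acting on $m_2$.

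**Definition 2.3.** The *double* $\mathcal D=\mathcal D_{Q,W}$ is the subalgebra of $\prod_{\mathsf F}\operatorname{End}(M_{\mathsf F})$ generated by the weight projectors $1_\omega$ and by the operators $a1_\omega$, $h1_\omega$, $b1_\omega$, for $a\in\mathcal A^+$, $h\in\mathcal H$, $b\in\mathcal A^-$. Its modules are understood to be direct sums of their weight spaces.

**Proposition 2.4.** *The following relations hold in $\mathcal D$:*
$$h_i(z)\,a=\big(h_i(z|A)\cup a\big)\,h_i(z),\qquad b\,h_i(z)=h_i(z)\,\big(h_i(z|B)\cup b\big),\tag{2.4}$$
$$b\,a=\sum(-1)^{\chi(B,A_2)}\operatorname{Res}_Z\!\left[\frac{b_1\cup a_1}{\zeta(A_2,Z)\,\zeta(B_2,Z)}\ a_2\ \mathsf h(Z)\ b_2\right].\tag{2.5}$$
*Here $Z=A_1=B_1$ and $\mathsf h(Z)=\prod_i\prod_{z\in Z_i}h_i(z)$. The denominators are expanded for large $Z$, and their coefficients act on $a_2$ and $b_2$ by cup product.*

*Proof.* Relations (2.4) hold because $h_i(z|-)$ is multiplicative in extensions.

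For (2.5), substitute (1.3) into (2.3). This gives
$$b\cdot(a*m)=\sum(-1)^{\chi(B,A_2+V_2)}\operatorname{Res}_B\!\left[b\cup(a_1*m_1)\,\frac{\zeta(A_1,V_2)\,\zeta(A_2,V_1)}{\zeta(A_2+V_2,\,A_1+V_1)}\right]a_2*m_2 .$$
Each denominator pairs a variable of $B$ with a variable outside $B$. After clearing denominators by a symmetric polynomial, we may therefore apply (1.2) and (2.2). This replaces $b\cup(a_1*m_1)$ by $(b_1\cup a_1)(b_2\cup m_1)/\zeta(V_1,A_1)$, expanded in $A_1\gg V_1$.

Put $Z=A_1$ and $B_2=V_1$. The product of all Euler classes and signs is now
$$\frac{(-1)^{\chi(B,A_2)}}{\zeta(A_2,Z)\,\zeta(B_2,Z)}\cdot\mathsf h(Z|V_2)\cdot\frac{(-1)^{\chi(B_2,V_2)}}{\zeta(V_2,B_2)} .$$
By (2.3), the residue in $B_2$ with the last factor produces $b_2\cdot m$. ∎

For vertices without loops, write $\mathsf e_i(p)$ and $\mathsf f_j(q)$ for the generators. Then (2.5) reads
$$\mathsf f_j(q)\mathsf e_i(p)-(-1)^{\chi(\delta_j,\delta_i)}\mathsf e_i(p)\mathsf f_j(q)=\delta_{ij}\operatorname{Res}(p\,q\,h_i).$$

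### 2.3. Triangular decomposition

Call a class of framings *dense* if, for each $\omega$, no nonzero element of $\mathcal H$ kills all its vacuum spaces of weight $\omega$. Free framings with independent equivariant parameters and unbounded ranks are dense.

**Theorem 2.5.** *Multiplication $\mathcal A^+\otimes\mathcal H\otimes\mathcal A^-\to\mathcal D1_\omega$ is an isomorphism. The algebra $\mathcal D$ acts faithfully on the modules of any dense class of framings.*

*Proof.* Surjectivity follows from Proposition 2.4.

For $a$ and $b$ of the same dimension vector, put $S(b,a)=\operatorname{Res}_Z[(b\cup a)\mathsf h(Z)]\in\mathcal H$. This depends on a choice of degrees $\nu$. By (2.5), $ba$ acts on vacuum spaces as $S(b,a)$.

We claim that $S$ is nondegenerate over $\operatorname{Frac}\mathcal H$, for every $\nu$. Let $a_1,\dots,a_n$ be linearly independent. By Lemma 1.1(2) and duality, there are $N\gg0$ and $b_1,\dots,b_n$ with $\det S(b_j,a_l)\ne0$ at $h_i=z^{-N}$. Replace $h_i$ by $z^{-N}(1-\epsilon z)^{N+\nu_i}$. The determinant is a polynomial in $\epsilon$ which is nonzero at $0$, hence at some $\epsilon\ne0$. Up to a scalar this $h_i$ is monic of degree $\nu_i$, and rescaling $h_i$ only rescales $S$. The same argument applies with $a$ and $b$ exchanged, proving the claim.

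Now suppose that $x=\sum a_j\,h_{jl}\,b_l\,1_\omega$ acts by zero on a dense class. Here the $a_j$ and $b_l$ belong to homogeneous bases, and the $h_{jl}$ are not all zero. We may assume $x$ is homogeneous. Let $e$ be minimal among the dimension vectors of the $b_l$ that occur.

Let $v$ be a vacuum vector of weight $\omega-e$, and let $a\in\mathcal A^+_e$. Only the $b_l$ of dimension $e$ act nontrivially on $av$. So, for every $b$ of the appropriate dimension,
$$0=b\,x\,a\,v=\sum_{j,l}S(b,a_j)\,h_{jl}\,S(b_l,a)\,v ,$$
where $l$ runs over those indices. By density the sum vanishes in $\mathcal H$. By nondegeneracy the corresponding $h_{jl}$ vanish, a contradiction. ∎

Thus $\mathcal D$ is presented by the products of $\mathcal A^\pm$ together with (2.4) and (2.5). The product on $\mathcal A^-$ is the opposite of the Hall product twisted by $(-1)^\chi$.

## 3. The deformed Drinfeld coproduct

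In this section we compute the action of $\mathcal D$ on a sum of two framings.

Let $\tau_u$ be the translation operator. On $\mathcal A^\pm$ it is pullback along the action of $\mathrm B\mathbb G_m$, and it sends $h_i(z)$ to $h_i(z-u)$. In the formulas below, the first tensor factor and its Chern roots are translated by $u$, and the result is expanded in $u^{-1}$:
$$\Delta(u)1_\omega=\sum_{\omega_1+\omega_2=\omega}1_{\omega_1}\otimes1_{\omega_2},\qquad \Delta(u)h_i(z)=h_i(z)\otimes h_i(z),$$
$$\Delta(u)a=\sum(-1)^{\chi(A_2,\gamma^{(1)})}\frac{a_1\,\mathsf h(A_2)\otimes a_2}{\zeta(A_1,A_2)},\qquad \Delta(u)b=\sum(-1)^{\chi(B_2,\gamma^{(1)})}\frac{b_1\otimes \mathsf h(B_1)\,b_2}{\zeta(B_2,B_1)}.\tag{3.1}$$
Here $\gamma^{(1)}$ is the grading of the first factor, read before applying $a_1$ and after applying $b_1$. The expression $\tau_u\oplus^*a/\zeta(A_1,A_2)$ is the Joyce–Liu coproduct of [JKL].

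**Theorem 3.1.** *These formulas define an algebra homomorphism $\Delta(u):\mathcal D\to\mathcal D\,\widehat\otimes\,\mathcal D((u^{-1}))$, where the completion is in the weights. It is vertex coassociative.*

*Proof.* Glue two framings $\mathsf F_1,\mathsf F_2$ at $\infty$, with potential $W_{\mathsf F_1}+W_{\mathsf F_2}-W$. Add a factor $\mathbb G_m$, with parameter $u$, scaling $\mathsf F_1$. Its fixed locus consists of the direct sums $V_1\oplus V_2$, and has normal Euler class $\zeta(V_1,V_2)\zeta(V_2,V_1)$. By localisation,
$$J=\oplus^*/\zeta(V_1,V_2):M\to M_1\otimes M_2,\qquad J^c=\oplus^*/\zeta(V_2,V_1):M^c\to M^c_1\otimes M^c_2$$
are isomorphisms preserving the pairing.

By (1.3), the operators $J(a*{-})J^{-1}$ and $J^c(b*{-})(J^c)^{-1}$ are
$$\sum\frac{a_1\otimes a_2}{\zeta(A_1,A_2)}\cdot\frac{\zeta(A_2,V_1)}{\zeta(V_1,A_2)},\qquad \sum\frac{b_1\otimes b_2}{\zeta(B_2,B_1)}\cdot\frac{\zeta(B_1,V_2)}{\zeta(V_2,B_1)} .$$
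Use (1.1), and apply $\dagger$ to the second operator. We obtain (3.1), with $\chi(-,V_1)$ in place of $\chi(-,\gamma^{(1)})$. The difference is a linear form $\ell$ depending only on $\mathsf F_1$. Multiplying $J$ and $J^c$ by $(-1)^{\ell(\dim V_2)}$ removes it.

So the formulas respect every relation of $\mathcal D$ when acting on $M_1\otimes M_2$. These tensor products form a faithful family by Theorem 2.5. Hence $\Delta(u)$ is a homomorphism.

Finally, $\zeta$ and $\mathsf h$ are multiplicative. So on generators both iterated coproducts are expansions of the same expression, obtained by restricting to $V_1\oplus V_2\oplus V_3$. ∎

## 4. Free fermions at a vertex without loops

Fix a vertex $k$ without loops. In this section we compare the two stability conditions at $k$.

### 4.1. Eliminating the vertex

Let $Q^\circ$ be obtained from $Q$ by deleting $k$ and adding an arrow $[\beta\alpha]$, of weight $t_\alpha+t_\beta$, for each path $j\xrightarrow{\alpha}k\xrightarrow{\beta}l$. Then $W$ becomes a potential $[W]$ on $Q^\circ$. We do the same for framed quivers.

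On the stack of $Q^\circ$-representations there are bundles
$$I=\bigoplus_{\alpha:j\to k}V_j\otimes L_\alpha^{-1},\qquad O=\bigoplus_{\beta:k\to l}V_l\otimes L_\beta ,$$
of ranks $r$ and $s$, where $L_\alpha$ is the character of weight $t_\alpha$. The new arrows form a free coordinate $x\in E=\operatorname{Hom}(I,O)$.

A representation of $Q$ is a representation of $Q^\circ$ together with a factorisation $I\to V_k\to O$ of $x$. It is cyclic if and only if the $Q^\circ$-representation is cyclic and $I\to V_k$ is onto. Put
$$P_+=\prod_{\iota\in I}(z-\iota),\qquad P_-=\prod_{o\in O}(o-z),\qquad\text{so that}\quad P_-/P_+=(-1)^sh_k,\quad \nu_k=s-r .$$

Call a framing *adapted* if $\operatorname{rk}G_k\equiv\sum_{k\to l}\gamma_{0,l}\pmod 2$, the sum being over arrows of $Q$. Adapted framings are dense, and from now on we consider only these. The parities of $r$ and $s$ are then functions of the weight.

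We write $\doteq$ for equality up to a sign depending only on the weight and on the degree of the operator. Multiplication by such a sign preserves any algebra containing the $1_\omega$.

### 4.2. Sheaves on the space of matrices

We work on $E$, equivariantly for $\mathrm{GL}(I)\times\mathrm{GL}(O)$, with coefficient ring $R$. Let $\widetilde{\mathscr M}$ be the direct image of the constant sheaf from the stack of factorisations $I\to V\to O$, summed over $v=\dim V$.

Let $\mathscr M_+$ and $\mathscr M_-$ be the direct images from the open substacks where $I\to V$ is onto, respectively where $V\to O$ is injective. These substacks are vector bundles over Grassmannians, and are proper over $E$.

We have restriction maps $\rho_\pm:\widetilde{\mathscr M}\to\mathscr M_\pm$. They have sections $\sigma_\pm$, given by the correspondences
$$\sigma_+:\ \{I\twoheadrightarrow V^\sharp\to V\to O\},\qquad \sigma_-:\ \{I\to V\to V^\flat\hookrightarrow O\},$$
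in which all middle terms have dimension $v$.

Identify $p_1\wedge\dots\wedge p_v$ with the symmetric polynomial $\det(p_j(z_l))/\prod_{j<l}(z_l-z_j)$. Then
$$\mathrm H(\widetilde{\mathscr M})=\Lambda(R[z]),\qquad \mathrm H(\mathscr M_\pm)=\Lambda(R[z]/P_\pm).$$
By localisation on the Grassmannian, $\sigma_\pm$ is Lagrange interpolation: it lifts to polynomials of degree less than $\deg P_\pm$.

Given subspaces $I_1\subset I$ and $O_1\subset O$, with quotients $I_2$ and $O_2$, the Hall correspondence at $k$ acts on cohomology by
$$\xi*\eta=\Lambda(P_-^{(2)})\xi\ \wedge\ \Lambda(P_+^{(1)})\eta .\tag{4.1}$$
Here $\Lambda(g)$ is induced by multiplication by $g$. This correspondence is a morphism $q^*(\widetilde{\mathscr M}\boxtimes\widetilde{\mathscr M})\to\iota^!\widetilde{\mathscr M}$, up to shift. The map $\iota$ includes the block triangular matrices in $E$, and $q$ takes their diagonal blocks.

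**Lemma 4.1.** *Let $\mathcal F=\Lambda(\mathbb K[z])$.*

(1) *The maps $\mathcal F\otimes\mathscr M_\pm\to\widetilde{\mathscr M}$, $\lambda\otimes m\mapsto\Lambda(P_\pm)\lambda\wedge\sigma_\pm m$, are isomorphisms of complexes.*

(2) *Let $X,X_1,X_2,Y$ be among the complexes $\widetilde{\mathscr M},\mathscr M_\pm$. Morphisms $X\to Y$, and morphisms $q^*(X_1\boxtimes X_2)\to\iota^!Y$, are determined by the induced maps to $\mathrm H(Y)$.*

*Proof.* (1) Up to sign these maps are Hall products with representations supported at $k$, on the right for $+$ and on the left for $-$. Stratify by the rank of $I\to V$, respectively $V\to O$. The summand in which $m$ has degree $v_1$ is supported on the closure of the rank $v_1$ stratum. It maps isomorphically to the direct image from that stratum. So the map is filtered, and an isomorphism on graded pieces.

(2) All these complexes are sums of shifted intersection complexes of rank strata, and each of those occurs in $\mathscr M_+$. The space $\operatorname{End}(\mathscr M_+)$ is the Borel–Moore homology of a variety stratified by vector bundles over products of Schubert cells. It is therefore free over $R$. The maximal torus has isolated fixed points, so after localisation this space becomes the endomorphism algebra of $\mathrm H(\mathscr M_+)$. This proves the first assertion.

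For the second, pass by adjunction to $X_1\boxtimes X_2\to q_*\iota^!Y$. The target is a hyperbolic restriction, hence again a sum of shifted intersection complexes [Br]. So the first argument applies. The cohomology of the target is free, and so embeds in $\mathrm H(Y)$ by localisation. ∎

For $\psi\in R((z^{-1}))$, let $\partial(\psi)$ be the odd derivation of $\Lambda(R[z])$ sending $p$ to $\operatorname{Res}(\psi p)$. On $\mathrm H(\mathscr M_\pm)$ put
$$\mathsf e_\pm(p)=pP_\mp\wedge{-},\qquad \mathsf f_\pm(p)=\partial(p/P_\pm).$$
These are given by Hecke correspondences, so they are morphisms of complexes. Writing $[\ ]_+$ for the polynomial part, we have
$$\partial(\psi/P_\pm)\,\sigma_\pm=\sigma_\pm\,\mathsf f_\pm([\psi]_+),\qquad \rho_\pm\circ(pP_\mp\wedge{-})=\mathsf e_\pm(p)\,\rho_\pm,\tag{4.2}$$
$$\partial(\psi)(\xi*\eta)=\partial(\psi P_-^{(2)})\xi*\eta+(-1)^{v_1}\,\xi*\partial(\psi P_+^{(1)})\eta .\tag{4.3}$$
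By Lemma 4.1(1) and (4.2), every $\partial(\psi)$ is a morphism of complexes. By Lemma 4.1(2), all such identities of linear algebra hold for the complexes themselves.

Now pull back to the moduli of $Q^\circ$-representations, apply $\varphi_{[W]}$, and take cohomology.

- Over the cyclic framed locus we get spaces $\widetilde M=\mathcal F\otimes M_+=\mathcal F\otimes M_-$, with $M_+=M$.
- Over the unframed stack, $\widetilde{\mathscr M}$ gives $\mathcal A^+$ and $\mathscr M_-$ gives a space $\mathcal S$, with $\mathcal A^+=\mathcal F*\sigma_-\mathcal S$.

The algebra $\mathcal A^+$ acts on $\widetilde M$ by the Hall product, and $\rho_+$ is a module map. For $\kappa\in\mathcal S$ and $m\in M_-$ define
$$\kappa\diamond m=\rho_-(\sigma_-\kappa*\sigma_-m).$$
Everything holds equally with compact supports, which we mark by a superscript $c$.

### 4.3. Changing the decomposition

An *operator* now means a family of operators, one for each adapted framing. Define algebras of operators on $M_\pm$, all containing the $1_\omega$:

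- $\mathcal C_\pm$ is generated by $\mathsf e_\pm$, $\mathsf f_\pm$ and the coefficients of $h_k$;
- $\mathcal R_+$ is generated by $\mathcal C_+$, $\mathcal H$ and $\mathcal A^+$;
- $\mathcal R_-$ is generated by $\mathcal C_-$, $\mathcal H$ and the operators $\kappa\diamond{-}$.

An operator on $\widetilde M=\mathcal F\otimes M_\pm$ has a matrix in the monomial basis of $\mathcal F$. We say it is *defined over* one of these algebras if, on each weight, every column has finitely many nonzero entries and they lie in that algebra. This property is closed under composition. The component along $z^{n_1}\wedge\dots\wedge z^{n_j}$ is extracted by
$$\rho_\pm\,\partial(z^{-n_j-1}/P_\pm)\cdots\partial(z^{-n_1-1}/P_\pm).\tag{4.4}$$

**Proposition 4.2.** *For each choice of sign:*

(1) *The operators $pP_+\wedge{-}$, $pP_-\wedge{-}$, $\partial(z^n/P_+)$, $\partial(z^n/P_-)$ for $n\in\mathbb Z$, and the projectors $\sigma_+\rho_+$, $\sigma_-\rho_-$, are defined over $\mathcal C_\pm$.*

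(2) *The identity map from $\mathcal F\otimes M_\pm$ to $\mathcal F\otimes M_\mp$ has finite columns, with entries in $\mathcal C_\mp\,\rho_\mp\sigma_\pm\,\mathcal C_\pm$.*

(3) *The actions of $\mathcal H$ and $\mathcal A^+$ on $\widetilde M$ are defined over $\mathcal R_\pm$.*

*Proof.* (1) and (2). Apply (4.4) to a column and move the contractions to the right. Each anticommutator with a wedge operator is a residue of a polynomial times $z^nh_k^{\pm1}$ or $z^n$. The remaining operators are evaluated by (4.2).

On a fixed column, both $\partial(z^{-n-1}/P_+)$ and $\partial(z^{-n-1}/P_-)$ vanish for large $n$, with a bound depending only on the column and $\nu_k$. This gives finiteness. It also makes the following product finite on each column:
$$\sigma_\pm\rho_\pm=\prod_{n\ge0}\big(1-(z^nP_\pm\wedge{-})\,\partial(z^{-n-1}/P_\pm)\big).$$

(3) The series $h_j(w)$ acts as $\Lambda(g)$ times a series of classes from $Q^\circ$, where
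$$g=\prod_{\alpha:j\to k}(w-z-t_\alpha)\Big/\prod_{\beta:k\to j}(w-z+t_\beta)\in\mathbb K[z]((w^{-1})).$$
So $h_j(w)(p\wedge\xi)=gp\wedge h_j(w)\xi$ and $\partial(\psi)h_j(w)=h_j(w)\partial(g\psi)$. By (4.2), the matrix entries are sums of products of $h_j(w)$ with operators $\mathsf f_\pm([z^{-n-1}g]_+)$. The sums are finite in each order in $w$.

Next take $a\in\mathcal A^+$ and the sign $+$. By (4.1), $a*{-}$ commutes with $\Lambda(P_+)\lambda\wedge{-}$ up to the sign $(-1)^{v_1|\lambda|}$. So we need only expand $a*\sigma_+m$. By (4.2) and (4.3),
$$\partial(z^{-n-1}/P_+)(a*\sigma_+m)\doteq\partial\big(z^{-n-1}h_k^{(2)}/P_+^{(1)}\big)a*\sigma_+m .$$
The right side is a finite sum $\sum a_j*\sigma_+(h_jm)$, with $a_j\in\mathcal A^+$ and $h_j$ polynomial in the coefficients of $h_k$. It vanishes for large $n$, because $\partial(z^{-N})a=0$ for $N\gg0$. At most $v_1$ contractions can be applied. Applying $\rho_+$ at the end gives entries in $\mathcal R_+$.

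Finally take the sign $-$. We have $a*(\lambda*\sigma_-m)=(a*\lambda)*\sigma_-m$, and $a*\lambda\in\mathcal F*\sigma_-\mathcal S$. So we need only expand $\sigma_-\kappa*\sigma_-m$. Now
$$\partial(z^{-n-1}/P_-)(\sigma_-\kappa*\sigma_-m)\doteq\sigma_-\kappa*\sigma_-\,\mathsf f_-\big([z^{-n-1}P_+^{(1)}/P_-^{(1)}]_+\big)m .$$
The coefficients of the polynomial in brackets act on $\kappa$, and the polynomial vanishes for large $n$. Iterating and applying $\rho_-$ gives sums of terms $\kappa'\diamond\mathsf f_-(p_1)\cdots\mathsf f_-(p_j)m$. ∎

Let $\mathcal C$ be the algebra of operators on $M_+\oplus M_-$ generated by $\mathcal C_\pm$, $\rho_-\sigma_+$ and $\rho_+\sigma_-$. Let $1_\pm$ be the two projectors.

**Corollary 4.3.** (1) *$1_\pm\mathcal C1_\pm=\mathcal C_\pm$ and $\mathcal C1_\pm\mathcal C=\mathcal C$.*

(2) *$\mathcal C$ and $\mathcal R_+$ generate the same algebra as $\mathcal C$ and $\mathcal R_-$. The same holds with compact supports.*

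(3) *$\mathcal C^\dagger=\mathcal C$.*

(4) *Where $\pm\nu_k=n\ge0$, there are mutually inverse isomorphisms $M_\mp\cong\Lambda(\mathbb K^n)\otimes M_\pm$ with components in $\mathcal C$.*

*Proof.* (1) A word in the generators of $\mathcal C$ from $M_\pm$ to itself has the form $\rho_\pm y\,\sigma_\pm$, with $y$ a product of operators from Proposition 4.2(1) and coefficients of $h_k$. So it lies in $\mathcal C_\pm$. Composing the two matrices of Proposition 4.2(2) writes each $1_\mp1_\omega$ as an element of $\mathcal C1_\pm\mathcal C$.

(2) Each remaining generator of $\mathcal R_\mp$ has the form $\rho_\mp y\,\sigma_\mp$, with $y$ as in Proposition 4.2(3). Expand it in the decomposition $\mathcal F\otimes M_\pm$, using Proposition 4.2(2).

(3) Define $\dagger$ on $M_-$ by the same formula as on $M_+$. Both $\rho_-\sigma_+$ and $\rho_+\sigma_-$ are given by the correspondence $\{I\twoheadrightarrow V^\sharp\to V^\flat\hookrightarrow O\}$, so they are transposes of each other. Formula (2.3) gives $\mathsf e_+(p)^\dagger=(-1)^s\mathsf f_+(p)$.

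For $M_-$, use the correspondence
$$\{U\subset U_2\subset O:\ \dim U_2/U=1,\ x(I)\subset U\},\tag{4.5}$$
with $p(c_1(U_2/U))$ inserted. From $U_2$ to $U$ it acts by $-\mathsf f_-(p)$, and from $U$ to $U_2$ by $(-1)^{\dim U}\mathsf e_-(p)$. Since $\chi(\delta_k,V)=v-s$, we get $\mathsf f_-(p)^\dagger\doteq\mathsf e_-(p)$.

(4) If $s-r=n\ge0$, then $R[z]_{<s}=R[z]_{<r}\oplus P_+R[z]_{<n}$. So a finite block of the matrix in Proposition 4.2(2) is invertible, with inverse a block of the opposite matrix. The other case is symmetric. ∎

## 5. Mutation is a Morita equivalence

In this section we identify $M_-$ with the module of the mutated framing and prove Theorem C.

### 5.1. The mutated quiver

Following [DWZ, KY], let $Q'$ be $Q^\circ$ together with the vertex $k$ and the reversed arrows $\alpha^*,\beta^*$, of weights $-t_\alpha,-t_\beta$. Put
$$W'=[W]+\sum_{\alpha,\beta}[\beta\alpha]\,\alpha^*\beta^* .$$
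A representation of $Q'$ is a representation of $Q^\circ$ with maps $O\to V'\to I$. Writing $y$ for their composite, the potential is $[W](x)+\operatorname{tr}(xy)$.

The same recipe mutates a framing $\mathsf F$ to a framing $\mathsf F'$ of $(Q',W')$. We choose $\gamma_0'$ so that gradings transform by (0.1) when $V'=O/V$. Primes denote objects attached to $Q'$.

### 5.2. Seiberg duality

Let $\mathcal S'$ be the critical cohomology of the unframed representations of $Q'$ with $O\to V'$ onto. Lemma 4.1(1), applied to $Q'$, shows that $\mathcal A'^+$ is generated by $\sigma'_+\mathcal S'$ and the elements $\mathsf e'(p)$ of dimension $\delta_k$.

**Proposition 5.1.** *There are isomorphisms $\theta:M_-\to M'$ and $\theta:\mathcal S\to\mathcal S'$, and likewise with compact supports, under which:*

(1) *$h'_k(z)=h_k(z)^{-1}$, and $h'_j(z)=h_j(z)\prod_{\beta:k\to j}h_k(z+t_\beta)$ for $j\neq k$;*

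(2) *$\mathsf e'(p)\doteq\mathsf f_-(p)$;*

(3) *$\sigma'_+\theta(\kappa)$ acts as $\kappa\diamond{-}$, up to $\doteq$;*

(4) *$y^{\dagger'}\doteq y^\dagger$ for every homogeneous operator $y$.*

*Proof.* Work over the Grassmann bundle of subspaces $U\subset O$, and put $V=U$ and $V'=O/U$. The space defining $\mathscr M_-$ is the subbundle $E_3=\operatorname{Hom}(I,U)$ of $E$. The space for $Q'$ is $E\times E_3^\perp$, where $E_3^\perp=\operatorname{Hom}(O/U,I)$. Let $\theta$ be the Knörrer isomorphism of Lemma A.1.

On the critical locus, $y=-\partial_x[W]$ is a combination of paths in $Q^\circ$. So a critical representation with $O\twoheadrightarrow V'$ is cyclic for $Q'$ if and only if it is cyclic for $Q^\circ$. For the same reason the two notions of compact support agree. Thus $\theta$ gives the stated isomorphisms.

(1) Substitute $V'=O-V$ in (1.1).

(2) Over $\{U\subset U_2\}$, the operator $\mathsf e'(p)$ uses the Gysin map from $E\times\operatorname{Hom}(I,U_2)^\perp$ to $E\times E_3^\perp$. By Lemma A.1(3), this corresponds to $(-1)^r$ times restriction from $\operatorname{Hom}(I,U_2)$ to $E_3$. The result is the correspondence (4.5).

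(3) Use the index $1$ for the subrepresentation and $2$ for the quotient. Let $\Gamma$ parametrise extensions of the data at the vertices $j\neq k$ and the arrows of $Q$ between them, together with subspaces
$$U_1\subset O_1,\qquad U_2\subset O_2,\qquad U_1\subset U\subset\widetilde U_2 .$$
Here $\widetilde U_2\subset O$ is the preimage of $U_2$, and $\dim U=\dim U_1+\dim U_2$. Over $\Gamma$ consider the subbundle
$$E_1=\{x:\ x(I_1)\subset U_1,\ x(I)\subset\widetilde U_2\}\subset E .$$
Its annihilator is $E_1^\perp=\{y:\ y(U_1)=0,\ y(\widetilde U_2)\subset I_1\}$. The quotient $E_1/(E_1\cap E_3)$ is the bundle $\operatorname{Hom}(I_2,\widetilde U_2/U)$, of rank $r_2v_1'$.

Compose the correspondences defining $\rho_-(\sigma_-\kappa*\sigma_-m)$. The map $V_1\to U_1$ in $\sigma_-$ is forced to be an isomorphism, because $V\to O$ is injective. So $\kappa\diamond m$ is computed in four steps:

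- pull $\kappa\boxtimes m$ back to $E_1$;
- restrict to $E_1\cap E_3$;
- push forward to $E_3$;
- push forward along $\Gamma$.

By transversality inside $E_1+E_3$, the middle two steps equal the pushforward to $E_1+E_3$ followed by restriction to $E_3$.

For $Q'$, compose the correspondences defining $\rho'_+(\sigma'_+\theta\kappa*\sigma'_+\theta m)$. The composite consists of the points of $\Gamma$, with $x$ block triangular and $y\in E_1^\perp\cap E_3^\perp$. Pull $\theta\kappa\boxtimes\theta m$ back to the space of block triangular $x$ and $y\in E_1^\perp$, and push it forward to $E\times E_1^\perp$. This gives $\theta_{E_1}(\kappa\boxtimes m)$.

It remains to restrict to $E\times(E_1+E_3)^\perp$, push forward to $E\times E_3^\perp$, and push forward along $\Gamma$. By Lemma A.1(3), these steps match those for $\diamond$, up to the sign $(-1)^{r_2v'_1}$. This sign depends only on the weight and the degree.

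(4) Let $y$ change the ranks $(r,s,v,v')$ by $(r_1,s_1,v_1,v_1')$, starting from $(r_2,s_2,v_2,v_2')$. The terms in which the Euler forms of $Q$ and $Q'$ differ are
$$\chi:\ v_1v_2-r_1v_2-v_1s_2,\qquad \chi':\ v_1'v_2'-s_1v_2'-v_1'r_2-r_1s_2 .$$
Since $v'=s-v$, we get $\chi'-\chi=-r_1v_2'-v_1'r_2$. By Lemma A.1(2), $\theta$ multiplies the pairing by $(-1)^{rv'}$. It therefore changes the transpose of $y$ by $(-1)^{r_1v_1'+r_1v_2'+r_2v_1'}$. The total discrepancy is $(-1)^{r_1v_1'}$, which depends only on the degree. ∎

### 5.3. The main theorem

**Theorem 5.2.** *There is an equivalence $\Phi_k:\mathcal D\text{-Mod}\to\mathcal D'\text{-Mod}$ with $\Phi_kM_{\mathsf F}\cong M_{\mathsf F'}$ for every adapted framing $\mathsf F$. For any module $N$ and $n\ge0$, identifying weights by (0.1), we have*
$$(\Phi_kN)_{\nu_k=n}\cong\Lambda(\mathbb K^n)\otimes N_{\nu_k=n},\qquad N_{\nu_k=-n}\cong\Lambda(\mathbb K^n)\otimes(\Phi_kN)_{\nu_k=-n},$$
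*where $\mathbb K^n$ has degree $\delta_k$.*

*Proof.* Adapted framings are dense. So by Theorem 2.5, $\mathcal D$ is the algebra of operators on $M_+$ generated by $\mathcal R_+$ and $(\mathcal R_+^c)^\dagger$.

The mutations of adapted free framings are dense for $Q'$. Indeed, their vacuum spaces are one-dimensional. On them $h'_k$ is the inverse of the series attached to $(F_k,G_k)$. For $j\neq k$, $h'_j$ is the series attached to $(F_j,G_j)$, times a series depending only on $(F_k,G_k)$. Every weight is reached with arbitrarily large ranks and independent parameters.

So $\mathcal D'$ acts faithfully on the family $M'=M_-$. By Proposition 5.1 and Corollary 4.3(3), it is the algebra generated by $\mathcal R_-$ and $(\mathcal R_-^c)^\dagger$.

Now apply Corollary 4.3(2), and apply $\dagger$ to its compactly supported version. It follows that $\mathcal C$ and $\mathcal D$ generate the same algebra $\mathcal E$ of operators on $M_+\oplus M_-$ as $\mathcal C$ and $\mathcal D'$.

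Consider a word in $\mathcal C$ and $\mathcal D$ from $M_+$ to itself. Each maximal subword in $\mathcal C$ lies in $1_+\mathcal C1_+=\mathcal C_+\subset\mathcal D$. The same argument applies to $\mathcal D'$. With Corollary 4.3(1) we obtain
$$1_+\mathcal E1_+=\mathcal D,\qquad 1_-\mathcal E1_-=\mathcal D',\qquad \mathcal E1_+\mathcal E=\mathcal E=\mathcal E1_-\mathcal E .$$
Hence $N\mapsto1_\pm N$ are equivalences from $\mathcal E$-modules to $\mathcal D$-modules and to $\mathcal D'$-modules. Let $\Phi_k=1_-\mathcal E1_+\otimes_{\mathcal D}{-}$ be the resulting equivalence.

Since $M_+\oplus M_-$ is an $\mathcal E$-module, $\Phi_kM_{\mathsf F}\cong M_{\mathsf F'}$. The isomorphisms of Corollary 4.3(4) are identities in $\mathcal E$, so they hold in every $\mathcal E$-module. ∎

Taking characters gives Theorem C.

**Corollary 5.3** (odd reflections). *Suppose that $\#\{j\to k\}=\#\{k\to j\}$ for all $j$. Then the direct factors of $\mathcal D$ and $\mathcal D'$ on which $\nu_k=0$ are isomorphic.*

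*Proof.* The generators preserve $\nu_k$. Where $\nu_k=0$, the elements $\rho_-\sigma_+$ and $\rho_+\sigma_-$ of $\mathcal E$ are mutually inverse. ∎

### 5.4. Reduction

A $T$-equivariant automorphism of $\mathbb CQ$ fixing the vertices preserves all our correspondences and the series $h_i$. It therefore identifies the doubles of the two potentials it relates.

Now add arrows $c:i\to j$ and $c^*:j\to i$ of opposite weights, and add $cc^*$ to $W$. The series (1.1) do not change. Apply Lemma A.1 to $E=\operatorname{Hom}(V_i,V_j)$ and its zero subbundle. This identifies the CoHAs, and the modules of framings whose potentials have no further terms in $c,c^*$. Those framings are dense.

In the Hall correspondence, apply Lemma A.1(3) to the subbundle of strictly block triangular maps. It shows that a class of dimension $e$ acts on $M_d$ in the same way, up to $(-1)^{e_jd_i}$. Rescaling $M_d$ by $(-1)^{d_j\gamma_{0,i}}$ makes this sign a function of the weight and the degree. The change of $\chi$ cancels the sign in Lemma A.1(2), as in Proposition 5.1(4). By Theorem 2.5 the two doubles are isomorphic.

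Theorem C therefore also holds for the reduced mutation of [DWZ], whenever the reduction is achieved by an equivariant polynomial automorphism.

## Appendix A. Vanishing cycles

We write $\varphi_w$ for the sum of the vanishing cycle functors over all critical values of $w$. For smooth quotient stacks with functions we use the following standard facts [Da, DM, Ma].

- There are pullbacks and proper pushforwards, satisfying transverse base change and the projection formula.
- The functor $\varphi$ commutes with pushforward to the affine quotient.
- The Thom–Sebastiani isomorphism holds. The Künneth formula holds over the field $\mathbb K$.
- Restriction of $\varphi_{-w}\boxtimes\varphi_w$ to the diagonal gives the cup product with values in $\mathbb Q$. It realises the Verdier duality $\mathbb D\varphi_w\cong\varphi_{-w}\mathbb D$.

We also need Knörrer periodicity, with its signs. Let $E$ be a vector bundle on a smooth stack $\Gamma$, with a function $w$ on its total space. Let $E'\subset E$ be a subbundle of corank $n$. Put $\widetilde w=w+\langle\ ,\ \rangle$ on $E\times_\Gamma E'^\perp$. Pulling back from $E'$ to $E'\times_\Gamma E'^\perp$ and pushing forward defines a map of complexes on $E$,
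$$\theta_{E'}:\ \varphi_w\mathbb Q_{E'}\to\mathrm{pr}_*\varphi_{\widetilde w}\mathbb Q[2n].$$

**Lemma A.1.** (1) *$\theta_{E'}$ is an isomorphism. It commutes with pullback and proper pushforward in $\Gamma$.*

(2) *It multiplies the duality pairing by $(-1)^n$.*

(3) *For $E''\subset E'$ we have*
$$\mathrm{res}\circ\theta_{E''}=\theta_{E'}\circ\mathrm{Gys},\qquad \mathrm{Gys}\circ\theta_{E'}=(-1)^{\operatorname{rk}E'/E''}\,\theta_{E''}\circ\mathrm{res}.$$
*On the left these are restriction and Gysin maps for $E\times E'^\perp\subset E\times E''^\perp$. On the right they are those for $E''\subset E'$.*

*Proof.* Locally choose coordinates $x$ normal to $E'$, with dual coordinates $y$ on $E'^\perp$. Write $w=w|_{E'}+\langle x,g\rangle$. After the substitution $y\mapsto y-g$, the map $\theta$ is the Thom–Sebastiani product with the class of $\{x=0\}$ for the function $\langle x,y\rangle$. This class generates the vanishing cohomology, so $\theta$ is an isomorphism. Its compatibilities in (1) are transverse base change.

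Statement (2) compares two maps between equally shifted perverse sheaves, so it may be checked locally. Give $x$ and $y$ weights $t$ and $-t$. The self-pairing of the generator is then $t^{2n}/(t^n(-t)^n)=(-1)^n$.

The first identity in (3) is base change for the transverse intersection of $E''\times E''^\perp$ with $E\times E'^\perp$. The projection $\mathrm{pr}$ is a closed embedding on the critical locus, so it commutes with duality. The second identity is then the Verdier dual of the first, by (2). ∎
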